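# Exact Constants for Random Matching in the Plane from Gaussian Fields with Varying Local Anisotropy

Claude

*Autonomous unpublished manuscript*

## Abstract

The shortest matching between two samples of $n$ uniform points in a square has length of order $\sqrt{n\log n}$. Whether the normalized length converges is a problem posed by Talagrand. We prove that it does. More generally, we find the limit when the cost is the $p$-th power of any norm, $1\le p<\infty$, and the points have any density bounded above and below on a Lipschitz domain. The optimal transport field is described by a diffusion equation driven by white noise, with a diffusion matrix that varies with position and is chosen at each scale from the coarser scales. The constant is the value of a control problem for this matrix. For $p=1$ it is given by a Monge–Ampère equation, and for Euclidean length it is approximately $0.340$.

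## 1 Introduction

Optimal matchings of random points are a basic model in combinatorial optimization, and their cost measures how fast an empirical distribution approaches its mean. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent and uniform in the unit square, and let
$$M_n=\min_{\pi}\sum_{i=1}^n|X_i-Y_{\pi(i)}|,$$
with the minimum over permutations. Ajtai, Komlós and Tusnády (1984) proved that $M_n$ has order $\sqrt{n\log n}$. The existence of a limit for $\mathrm E M_n/\sqrt{n\log n}$ is asked in Talagrand (2014, Research Problem 4.3.3).

In dimension three and higher, the corresponding limits follow from subadditivity, because the cost comes mostly from the smallest scales (Dobrić and Yukich, 1995; Barthe and Bordenave, 2013; Goldman and Trevisan, 2021). But in the plane all scales between $n^{-1/2}$ and $1$ contribute. Unless the cost is quadratic, their contributions also interact.

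The goal of this paper is to compute this interaction. We prove that
$$\frac{M_n}{\sqrt{n\log n}}\longrightarrow\frac{|w(0)|}{\sqrt{2\pi}},$$
where $w$ is the convex solution of $\det D^2w=w^{-2}$ in the unit disc with zero boundary values. We also obtain the limit for every finite power $p\ge1$ of every norm.

To our knowledge, the limit has previously been found only for the squared Euclidean distance. Caracciolo et al. (2014) predicted that constant by linearizing the problem to a Poisson equation, and Ambrosio, Stra and Trevisan (2019) proved the prediction. Non-uniform densities were studied by Benedetto and Caglioti (2020), and Ambrosio, Goldman and Trevisan (2022) settled the quadratic case for Hölder densities on Lipschitz domains. For other powers $p>1$, Ambrosio, Vitillaro and Trevisan (2024) related the cost on the torus to the energy of a nonlinear Poisson equation. This is the closest earlier work, and it leaves the convergence of that energy open.

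Our starting point is a construction from spatial statistics. Extending Lindgren, Rue and Lindström (2011), Fuglstad et al. (2015) obtain non-stationary Gaussian fields from the operator $\kappa^2-\nabla\cdot H(x)\nabla$, where a vector field steers the matrix $H$. We take $\kappa=0$ and let the steering field be the transport already assigned to coarser scales.

Several other ideas are borrowed. Building a test function scale by scale goes back to Ajtai, Komlós and Tusnády (1984). Treating the logarithm of the scale as time is familiar from critical homogenization (Chatzigeorgiou et al., 2022), and duality between gradient and divergence-free fields is classical in homogenization (Jikov, Kozlov and Oleinik, 1994). Control problems with a determinant constraint appear in Gaveau (1977).

Section 2 introduces the class of fields and Section 3 gives examples. Section 4 states the main theorems, Section 5 extends the case $p=1$ to arbitrary compactly supported distributions, and Section 6 discusses what remains open. The main theorems are proved in Appendices A and B.

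## 2 New class of transport fields

Fix a norm $\|\cdot\|$ on $\mathbb R^2$, with dual norm $\|\cdot\|_*$, and fix $1\le p<\infty$. The Euclidean norm is $|\cdot|$, and $z^\perp$ is $z$ rotated by $90^\circ$. For probability measures let
$$d_p(\mu,\nu)=\min_\pi\Big(\int\|x-y\|^p\,d\pi(x,y)\Big)^{1/p},$$
with the minimum over couplings. For the empirical measures of two samples of size $n$, the least cost of a matching is $n\,d_p^p$.

The following picture motivates the definitions and is not used in the proofs. When $\mu$ and $\nu$ are nearly uniform, $d_p^p$ is close to the least value of $\int\|j\|^p$ over fluxes $j$ with $\nabla\cdot j=\mu-\nu$. For random samples the right-hand side resembles white noise. Any field $H$ of positive definite matrices gives an admissible flux through
$$\nabla\cdot H(x)\nabla u=\mu-\nu,\qquad j=H\nabla u. \tag{1}$$
The choice $H=I$ is that of Caracciolo et al. (2014). Where the coarse scales have already produced a flux $z$, however, the price of a further fluctuation depends on its direction relative to $z$. The matrix $H$ should then favour the cheaper direction.

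To make this precise, write $z=|z|e(\theta)$ with $e(\theta)=(\cos\theta,\sin\theta)$. A *profile* is a square integrable function $P$ from the circle to $\mathbb R^2$. It stands for the vector field $P(\theta)/|z|$. For constant $H$ with $\det H=1$, a unit point source in Equation (1) produces the flux with profile
$$P_H=\frac{e}{2\pi\,e^{\mathrm T}H^{-1}e}. \tag{2}$$
The gradient of $a\log|z|+g(\theta)$ has profile $ae+g'e^\perp$. Accordingly, put
$$\mathfrak G=\Big\{ae+be^\perp:\ a\in\mathbb R,\ \int b\,d\theta=0\Big\},\qquad \mathfrak S=\{P^\perp:P\in\mathfrak G\}.$$
These two spaces are orthogonal complements of each other. The profiles in $\mathfrak S$ are divergence-free, and those in $P_I+\mathfrak S$ carry a unit source.

Seen from a fixed point, a source at distance $n^{-t/2}$ has a scale $t\in[0,1]$ and a direction $\theta$. Let $\mathcal W$ be Gaussian white noise in these coordinates, with intensity $dt\,d\theta$. Let $(\mathcal F_t)$ be its filtration, and write
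$$\mathcal W(s,t;P)=\int_s^t\!\!\int P(\theta)\,\mathcal W(du,d\theta),\qquad J=\mathcal W(0,1;P_I).$$
Call a random variable *smooth at time $s$* if it is a smooth function, bounded with all its derivatives, of finitely many variables $\mathcal W(s',t';g)$ with $t'\le s$ and $g$ smooth and real-valued. Let $\mathcal G$ consist of the finite sums
$$G=\sum_i A_i\,\mathcal W(s_i,t_i;P_i),\qquad 0\le s_i<t_i<1, \tag{3}$$
where $P_i\in\mathfrak G$ is smooth and $A_i$ is smooth at time $s_i$. Let $\mathcal S=\{G^\perp:G\in\mathcal G\}$.

The variable $J$ represents the isotropic flux at one point. An element of $\mathcal S$ represents a divergence-free correction that depends, at each scale, on the coarser scales. The least cost within this class is
$$\alpha_p=\inf_{S\in\mathcal S}\big(\mathrm E\|J+S\|^p\big)^{1/p}. \tag{4}$$

## 3 Examples of fields

Throughout, $B$ is a standard planar Brownian motion.

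### 3.1 Stationary fields

**Example 3.1 (Constant anisotropy).** Use the profile $P_H$ at every scale. By Proposition B.1 the flux is Gaussian with covariance $H/4\pi$. Thus anisotropy changes the shape of the covariance but not its determinant.

For the Euclidean norm, nothing is gained in this way. The function $\sigma\mapsto\mathrm E|\sigma B_1|^p$ is convex and invariant under conjugation by rotations. Averaging $\sigma=H^{1/2}$ with its conjugate by a quarter turn gives $\frac12(\operatorname{tr}\sigma)I$, and $\frac12\operatorname{tr}\sigma\ge1$. So $H=I$ is the best constant choice.

### 3.2 Non-stationary fields

When $H$ depends on the coarser scales, the flux becomes a martingale with a controlled covariance. Let $\Sigma$ be the closed convex set of symmetric positive definite matrices with determinant at least $1$. Define
$$\Lambda_p=\inf_\sigma\ \mathrm E\,\Big\|\int_0^1\sigma_t\,dB_t\Big\|^p, \tag{5}$$
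where $\sigma$ ranges over bounded $\Sigma$-valued processes predictable in the filtration of $B$. Proposition B.2 shows that $\alpha_p^p=(4\pi)^{-p/2}\Lambda_p$.

**Example 3.2 (Varying anisotropy).** Take the Euclidean norm. For $p=2$, Itô's isometry and $\operatorname{tr}\sigma^2\ge2$ give $\Lambda_2=2$. For every other $p$,
$$\Lambda_p<\mathrm E|B_1|^p.$$
To see this, put $c(z)=|z|^p$ and $\bar u(t,z)=\mathrm Ec(z+B_t)$. Take $\sigma_t=\exp(\epsilon A_t)$ with $A_t$ bounded, predictable, symmetric and traceless. Since $\nabla c(B_1)=\int_0^1D^2\bar u(1-t,B_t)\,dB_t$, the derivative of the cost at $\epsilon=0$ is
$$\mathrm E\int_0^1\operatorname{tr}\big(A_tD^2\bar u(1-t,B_t)\big)\,dt.$$
If this vanishes for all $A$, then $D^2\bar u$ is everywhere a multiple of the identity. Then $\bar u(t,\cdot)$ is a quadratic polynomial, which forces $p=2$.

So for $p\ne2$ the best field must have varying anisotropy.

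## 4 Matching constants

Let $D\subset\mathbb R^2$ be a bounded connected open set with Lipschitz boundary. Let $\rho$ be a probability density that vanishes off $D$ and lies between two positive constants on $D$. No continuity is assumed.

Let $\mu_n$ and $\nu_m$ be the empirical measures of independent samples from $\rho$, of sizes $n$ and $m=m_n\ge n$. We allow $m=\infty$, with $\nu_\infty=\rho\,dx$. Put $N=(1/n+1/m)^{-1}$.

**Theorem 4.1.** *For every norm and every $1\le p<\infty$,*
$$\Big(\frac{8\pi N}{\log n}\Big)^{p/2}d_p(\mu_n,\nu_m)^p\longrightarrow\Lambda_p\int_D\rho^{1-p/2}\,dx$$
*in $L^q(\mathrm P)$ for every finite $q$.*

For the squared Euclidean distance on the unit square, with $m=n$, this gives the known value $\log n/(2\pi n)$.

For $p=1$ the control problem can be solved. Let $K=\{y:\|y\|_*\le1\}$. There is a unique convex function $w$, continuous on $K$ and smooth in its interior, such that
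$$\det D^2w=w^{-2}\ \text{ in }\operatorname{int}K,\qquad w=0\ \text{ on }\partial K. \tag{6}$$
This holds on any bounded convex domain; see Le (2022, Theorem 1.1), which builds on Cheng and Yau (1977).

**Theorem 4.2.** *For every norm, $\Lambda_1=\sqrt2\,|w(0)|$.*

In particular $\Lambda_p\ge\Lambda_1^p>0$ for all $p$.

**Example 4.1 (Euclidean length).** By uniqueness $w$ is radial, and Equation (6) becomes
$$w(s)^2w'(s)w''(s)=s,\qquad w'(0)=0,\quad w(1)=0.$$
With $m=n$ the two theorems give $M_n/\sqrt{n\log n}\to|w(0)|/\sqrt{2\pi}$. Numerical integration, which plays no part in the proofs, gives $|w(0)|\approx0.852$ and a limit of about $0.340$. The isotropic flux would give $8^{-1/2}\approx0.354$.

The optimal matrix found in Appendix B.3 is proportional to the inverse Hessian of a radial function of the coarse flux. It therefore has the form $\gamma I+vv^{\mathrm T}$ used by Fuglstad et al. (2015), with $v$ directed along or across that flux.

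## 5 Extensions

For $p=1$ the conditions on the density can be removed.

**Corollary 5.1.** *Let $\mu$ be any compactly supported probability measure on $\mathbb R^2$, and let $\rho$ be the density of its absolutely continuous part. Let $M_n$ be the length, in the norm $\|\cdot\|$, of the shortest matching between two independent samples of size $n$ from $\mu$. Then, in $L^1(\mathrm P)$,*
$$\frac{M_n}{\sqrt{n\log n}}\longrightarrow\frac{|w(0)|}{\sqrt{2\pi}}\int\sqrt\rho\,dx.$$

*Proof.* Let $Q$ be a square containing the support. For a finite measure $\mu'$ on $Q$, take independent Poisson processes $\Pi,\Pi'$ of intensity $n\mu'$ and put
$$Z_n(\mu')=(n\log n)^{-1/2}\sup\Big\{\int f\,d(\Pi-\Pi'):\ f\text{ is 1-Lipschitz},\ f(0)=0\Big\}.$$
For configurations of equal size the supremum is the matching length. Adding a point changes it by a bounded amount. Replacing the Poisson processes by samples of size $\lceil n\mu'(Q)\rceil$ therefore changes $Z_n$ by $o(1)$ in $L^1$. We use three facts.

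1. If $\mu'$ has a density $\rho'$ between two positive constants on $Q$, then $Z_n(\mu')\to|w(0)|(2\pi)^{-1/2}\int\sqrt{\rho'}$ in $L^1$, by Theorems 4.1 and 4.2.
2. If $\mu'$ is carried by a square $Q'$, then $\limsup\mathrm EZ_n(\mu')\le C\sqrt{|Q'|\,\mu'(Q')}$. This follows by scaling from the bound $\mathrm EM_k\le C\sqrt{k\log k}$, $k\ge2$, which holds uniformly over all distributions on the unit square (Bobkov and Ledoux, 2021).
3. Under superposition, $|Z_n(\mu'+\mu'')-Z_n(\mu')|\le Z_n(\mu'')$.

Apart from mass $\epsilon$, the singular part of $\mu$ is carried by finitely many disjoint squares of total area at most $\epsilon$. By facts 2 and 3 and the Cauchy–Schwarz inequality, removing it changes $Z_n$ by at most $C\sqrt\epsilon+o(1)$ in $L^1$. By the same facts, replacing $\rho$ with $\min(\rho,1/\epsilon)+\epsilon1_Q$ has an effect that vanishes as $\epsilon\to0$. Now apply fact 1 and let $\epsilon\to0$. ∎

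## 6 Discussion

The upper and lower bounds agree for a structural reason. In the limit, every centred random vector is a stochastic integral over scales, and its integrand splits into a gradient profile and a divergence-free profile. Both parts can be realized from the sample. The divergence-free parts improve the flux, and the gradient parts supply test functions. The anisotropic equation then reduces the choice of a profile to the choice of a $2\times2$ matrix.

Several questions remain. The proof gives no rate of convergence and does not cover $p=\infty$. For general $p$ the constant is identified by Equation (5), but we do not evaluate it. The associated Bellman equation is $\partial_tu=\sqrt{\det D^2u}$ with $u(0,z)=\|z\|^p$, and we construct a classical solution only for $p=1$.

## A Derivation of the limit

This appendix proves that $d_p(\mu_n,\nu_m)$, suitably scaled, converges to $\alpha_p(\int_D\rho^{1-p/2})^{1/p}$. Together with Proposition B.2 this is Theorem 4.1. Norms of function spaces always carry a subscript, and $p'$ is the exponent conjugate to $p$.

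### A.1 Duality

All random vectors in this subsection are functions of $\mathcal W$. By Itô's isometry, $\mathcal G$, $\mathcal S$ and the constants are mutually orthogonal.

**Lemma A.1.** *Let $1<q<\infty$, and let $Z\in L^q$ be a centred random vector orthogonal to $\mathcal S$. Then $Z$ lies in the $L^q$ closure of $\mathcal G$. The same holds with $\mathcal G$ and $\mathcal S$ exchanged.*

*Proof.* Let $h_t(\theta)$ be real-valued, smooth in $\theta$, a step function in $t$, and zero near $t=1$. The variables $\exp(i\int h\,d\mathcal W)$ span a dense subspace of complex $L^q$. The bounded martingale
$$E_t=\exp\Big(i\int_0^t\!\!\int h\,d\mathcal W+\frac12\int_0^t\!\!\int h^2\,d\theta\,du\Big)$$
satisfies $E_1=1+i\int E_t\,h\,d\mathcal W$. By the Burkholder–Davis–Gundy inequality, the Riemann sums of this integral converge in $L^q$. The real and imaginary parts of their coefficients are smooth at the left endpoints.

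Multiply by a fixed vector and split each profile into its components in $\mathfrak G$ and $\mathfrak S$, which are again smooth. This shows that $\mathbb R^2+\mathcal G+\mathcal S$ is dense in $L^q$, for every finite $q$.

For $G\in\mathcal G$ and $S\in\mathcal S$, the trace of the quadratic variation of $G+S$ is the sum of the traces for $G$ and for $S$. The Burkholder–Davis–Gundy and Doob inequalities therefore give
$$\|G\|_{L^q}+\|S\|_{L^q}\le C_q\|G+S\|_{L^q}.$$
Hence $Z=G+S$ with $G$ and $S$ in the respective closures. The vector $S=Z-G$ is orthogonal to $\mathcal S$. It is also orthogonal to $\mathcal G$ and to the constants. These spaces span a dense subspace of $L^{q'}$, so $S=0$. The other case is identical. ∎

**Lemma A.2.** *There is a random vector $G_*$ with $\mathrm E[G_*\cdot J]=\alpha_p$ such that $\|G_*\|_*$ has $L^{p'}$ norm at most $1$. It lies in the closure of $\mathcal G$ in $L^{p'}$ if $p>1$, and in $L^2$ if $p=1$.*

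*Proof.* The symmetry $\mathcal W\mapsto-\mathcal W$ sends $z+J+S$ to $z-J+S'$ with $S'\in\mathcal S$. So $z+J+S$ and $-z+J-S'$ have the same $L^p$ norm. Their average is $J+(S-S')/2$, and its norm is no larger.

Thus $\alpha_p$ is also the distance from $J$ to $\mathbb R^2+\mathcal S$. The Hahn–Banach theorem gives $G_*$ of norm at most $1$, orthogonal to $\mathbb R^2+\mathcal S$, with $\mathrm E[G_*\cdot J]=\alpha_p$. Apply Lemma A.1. ∎

### A.2 Local limits

Take $n$ large and put
$$L=\tfrac12\log n,\qquad \varepsilon_n=\sqrt{L/N},\qquad \xi=\frac{\mu_n-\nu_m}{\varepsilon_n},\qquad r(t)=n^{-t/2},\qquad r_*=L^{1/4}n^{-1/2}.$$
Then $r_*=o(\varepsilon_n)$ and $nr_*^2\to\infty$. For random fields, $Z_n=O(a_n)$ means that $\sup_x\|Z_n(x)\|_{L^q(\mathrm P)}\le C_qa_n$ for every finite $q$.

For bounded functions $k,k'$ we have $\operatorname{Cov}(\xi(k),\xi(k'))=L^{-1}\operatorname{Cov}_\rho(k,k')$. Bernstein's inequality gives
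$$\|\xi(k)\|_{L^q(\mathrm P)}\le C_qL^{-1/2}\big(\|k\|_{L^2(D)}+n^{-1/2}\|k\|_\infty\big). \tag{A.1}$$
The same bound holds for $\xi'=(\mu_n-\rho)/\varepsilon_n$ and $\xi''=(\nu_m-\rho)/\varepsilon_n$.

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $r<R/2$ put
$$\eta_{r,R}(z)=\chi(|z|/R)-\chi(|z|/r),\qquad \Gamma_{r,R}(z)=\eta_{r,R}(z)\frac{z}{2\pi|z|^2},\qquad \omega_r(z)=-\frac{\chi'(|z|/r)}{2\pi r|z|}.$$
Then $\omega_r$ is a radial probability density supported in $|z|\le r$, and $\nabla\cdot\Gamma_{r,R}=\omega_r-\omega_R$. For $0\le s<t<1$ and smooth $g$, define
$$J_n=\Gamma_{r_*,1}*\xi,\qquad Y_n(s,t;g)=\Big(\eta_{r(t),r(s)}(z)\frac{g(\theta)}{|z|}\Big)*(\rho^{-1/2}\xi).$$
By (A.1),
$$J_n=O(1),\qquad Y_n=O(1),\qquad \nabla^kY_n(s,t;g)=O\big(L^{-1/2}r(t)^{-k}\big)\quad(k=1,2). \tag{A.2}$$

Say that $Z_n$ has *local limit* $Z(x)$ if two conditions hold. First, $Z_n=O(1)$. Second, for almost every $(x,x')\in D^2$, the pair $(Z_n(x),Z_n(x'))$ converges in law to independent variables with the laws of $Z(x)$ and $Z(x')$. Computing two moments by dominated convergence then gives
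$$\int_DZ_n(x)\,dx\longrightarrow\int_D\mathrm EZ(x)\,dx\quad\text{in }L^2(\mathrm P). \tag{A.3}$$
Local limits pass through maps $\Psi(x,z)$ that are measurable in $x$, continuous in $z$, and bounded by a polynomial in $|z|$. They are unaffected by adding a field that is $O(1)$ and tends to zero in probability at almost every point.

**Lemma A.3.** *The field $J_n$ and any finite family of fields $Y_n(s,t;g)$ have joint local limit $\sqrt{\rho(x)}\,J$ and $\mathcal W(s,t;g)$.*

*Proof.* At fixed points these variables are sums of independent centred terms bounded by $C/(n\varepsilon_nr_*)$, which tends to zero. By Lindeberg's theorem it is enough to find the limiting covariances.

All kernels are bounded by $C|z|^{-1}1_{\{|z|\le1\}}$. So the product of means in $\operatorname{Cov}_\rho$ is bounded, and so is the whole of $\operatorname{Cov}_\rho$ for kernels centred at two distinct points. These terms vanish after division by $L$.

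For kernels $k,k'$ centred at the same point $x$, the remaining term is
$$L^{-1}\int k(z)k'(z)\,\varrho(x-z)\,dz,$$
where $\varrho$ is $1_D$, $\sqrt\rho$ or $\rho$. At a Lebesgue point of $\varrho$,
$$L^{-1}\int_{r_*/2\le|z|\le1}|\varrho(x-z)-\varrho(x)|\,|z|^{-2}\,dz\longrightarrow0,$$
because the contributions of the dyadic annuli tend to zero and there are at most $CL$ of them. We may thus replace $\varrho(x-z)$ by $\varrho(x)$. In the coordinates $|z|=e^{-Lt}$ and $\theta$, the measure $L^{-1}|z|^{-2}dz$ is $dt\,d\theta$, and the cutoffs converge to indicators of intervals. This gives the stated covariances. ∎

### A.3 Potentials

The next lemma realizes each element of $\mathcal G$ as an exact gradient. Its coefficients vary with position, but slowly compared with the fields that they multiply.

**Lemma A.4.** *Let $G\in\mathcal G$ and $h\in C_c^\infty(D)$. There are random functions $f_n\in C_c^\infty(D)$ such that $(J_n,\nabla f_n)$ has local limit $(\sqrt{\rho(x)}\,J,\ h(x)G)$. Moreover, $D^2f_n=O(n^{\tau/2})$ for some $\tau<1$.*

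*Proof.* Consider one term $A\,\mathcal W(s,t;P)$ of Equation (3), with $P=ae+g'e^\perp$. Write $R=r(s)$, $r=r(t)$ and $\eta=\eta_{r,R}$, regarded as a function of $|z|$. Put
$$k(z)=-a\int_{|z|}^\infty\eta(u)\frac{du}{u}+\eta(|z|)g(\theta),\qquad \phi_n=k*(\rho^{-1/2}\xi).$$
The kernel $k$ is smooth and supported in $|z|\le R$. It satisfies
$$|k(z)|\le C\Big(1+\log\frac{R}{\max(|z|,r)}\Big),\qquad \nabla k=\eta\,\frac{P(\theta)}{|z|}+g\nabla\eta.$$
The term $g\nabla\eta$ has bounded $L^2$ norm and supremum at most $C/r$. Hence (A.1) gives
$$\phi_n=O(RL^{-1/2}),\qquad \nabla\phi_n=Y_n(s,t;P)+O(L^{-1/2}),\qquad D^2\phi_n=O(1/r).$$

Define $A_n(x)$ by replacing each variable $\mathcal W(s',t';g)$ in $A$ with $Y_n(s',t';g)(x)$. Since $t'\le s$, we have $r(t')\ge R$. So (A.2) gives
$$\nabla A_n=O(L^{-1/2}R^{-1}),\qquad D^2A_n=O(R^{-2}).$$
The factor $R$ in $\phi_n$ cancels the factor $R^{-1}$ in $\nabla A_n$, and therefore
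$$\nabla(hA_n\phi_n)=hA_nY_n(s,t;P)+O(L^{-1/2}),\qquad D^2(hA_n\phi_n)=O(1/r).$$
Let $f_n$ be the sum of the functions $hA_n\phi_n$ over the terms of $G$. Take $\tau=\max_it_i$ and apply Lemma A.3. ∎

### A.4 Upper bound

**A flux inside the domain.** We first construct a kernel $T(x,y)$, for $y\in D$, that vanishes for $x\notin D$ and satisfies
$$|T(x,y)|\le\frac{C}{|x-y|},\qquad \nabla_x\cdot T(\cdot,y)=\delta_y-\beta\quad\text{on }\mathbb R^2,$$
with $\beta$ a fixed probability density. The construction is that of Bogovskii (1979).

The domain is a finite union of open sets $D_i$, each star-shaped with respect to a ball $U_i$ (Galdi, 2011, Lemma II.1.3). We may take the balls to have a common small radius. Assign each $y$ to the first $D_i$ that contains it. The field
$$\frac{x-y}{|U_i|\,|x-y|^2}\int_{|x-y|}^\infty1_{U_i}\Big(y+u\frac{x-y}{|x-y|}\Big)u\,du$$
has divergence $\delta_y-1_{U_i}/|U_i|$. Add the bounded flux obtained by sliding $U_i$ to $U_1$ along a polygonal path in $D$. The sum is $T$, with $\beta=1_{U_1}/|U_1|$.

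**Smoothing.** Put
$$\omega^D(x,y)=\frac{1_D(x)\,\omega_{r_*}(x-y)}{\int_D\omega_{r_*}(x'-y)\,dx'},\qquad \bar\mu(x)=\int\omega^D(x,y)\,\mu(dy).$$
By the interior cone condition, the denominator is bounded below and $\bar\rho\ge c>0$ on $D$. Also $d_p(\mu,\bar\mu)\le Cr_*$ for every probability measure $\mu$ on $D$. By (A.1), $\bar\mu_n-\bar\rho$ and $\bar\nu_m-\bar\rho$ are $O(L^{-1/4})$. Moreover, $\bar\rho$ is bounded and tends to $\rho$ almost everywhere.

Let $R=1/L$. If $\operatorname{dist}(y,\partial D)>R$, put
$$F(x,y)=\Gamma_{r_*,R}(x-y)+\int T(x,z)\,\omega_R(z-y)\,dz.$$
For the other $y\in D$, put $F(x,y)=\int T(x,z)\,\omega^D(z,y)\,dz$. In both cases $F(\cdot,y)$ vanishes off $D$, and
$$\nabla_x\cdot F(\cdot,y)=\omega^D(\cdot,y)-\beta,\qquad |F(x,y)|\le\frac{C}{|x-y|+r_*}.$$
Let $j_n^0$, $j_n'$ and $j_n''$ be the integrals of $F(x,\cdot)$ against $\xi$, $\xi'$ and $\xi''$. All three are $O(1)$ by (A.1).

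Fix $x\in D$. The difference $F(x,y)-\Gamma_{r_*,1}(x-y)$ is at most $C/(|x-y|+R)$ when $\operatorname{dist}(y,\partial D)>R$. For the other $y$ it is bounded by a constant depending on $x$. Hence
$$\mathrm E|j_n^0(x)-J_n(x)|^2\le C_x\frac{\log L}{L}\longrightarrow0.$$

Given $S=G^\perp\in\mathcal S$ and $h\in C_c^\infty(D)$, take $f_n$ from Lemma A.4 and put
$$j_n=j_n^0+(\nabla f_n)^\perp.$$
This field vanishes off $D$, has divergence $(\bar\mu_n-\bar\nu_m)/\varepsilon_n$, and has local limit $\sqrt\rho\,J+hS$.

**From flux to transport.** Let $\rho_0,\rho_1$ be probability densities on $D$, with $\rho_1$ bounded below. Let $j$ be bounded, vanish off $D$, and satisfy $\nabla\cdot j=\rho_0-\rho_1$ on $\mathbb R^2$. With $\rho_t=(1-t)\rho_0+t\rho_1$,
$$d_p(\rho_0,\rho_1)\le\int_0^1\Big(\int_D\|j\|^p\rho_t^{1-p}\,dx\Big)^{1/p}dt. \tag{A.4}$$
Indeed, $\rho_t$ solves the continuity equation with velocity $j/\rho_t$, which lies in $L^{3/2}(\rho_t\,dx\,dt)$. The superposition principle (Ambrosio, Gigli and Savaré, 2008, Theorem 8.2.1) gives a random integral curve of this velocity whose law at time $t$ is $\rho_t$. Minkowski's inequality then gives (A.4).

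For $0<\lambda\le1$ put
$$\rho_0=(1-\lambda)\bar\mu_n+\lambda\bar\rho,\qquad \rho_1=(1-\lambda)\bar\nu_m+\lambda\bar\rho.$$
Apply (A.4) between $\bar\mu_n$ and $\rho_0$, with flux $\lambda\varepsilon_nj_n'$. The interpolating density is at least $c\lambda t$, so
$$d_p(\bar\mu_n,\rho_0)\le C\lambda^{1/p}\varepsilon_n\|j_n'\|_{L^p(D)}.$$
The same holds for $\bar\nu_m$ and $\rho_1$, with $j_n''$. Taking $\lambda=1$ shows that
$$d_p(\mu_n,\nu_m)/\varepsilon_n\ \text{ has bounded moments of every order.} \tag{A.5}$$

Next apply (A.4) between $\rho_0$ and $\rho_1$, with flux $(1-\lambda)\varepsilon_nj_n$. Here $\rho_t\ge c\lambda$, and the three smoothed densities converge to $\rho$. Jensen's inequality and (A.3) give
$$\frac{d_p(\rho_0,\rho_1)^p}{\varepsilon_n^p}\le\int_D\|j_n\|^p\int_0^1\rho_t^{1-p}\,dt\,dx\longrightarrow\int_D\rho^{1-p}\,\mathrm E\|\sqrt\rho\,J+hS\|^p\,dx$$
in $L^2(\mathrm P)$. Let $\lambda\to0$, let $h\to\sqrt\rho$ in $L^p(D)$, and take the infimum over $S$. With
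$$\ell=\alpha_p\Big(\int_D\rho^{1-p/2}\,dx\Big)^{1/p},$$
the triangle inequality yields
$$\mathrm E\big(d_p(\mu_n,\nu_m)/\varepsilon_n-\ell\big)_+\longrightarrow0. \tag{A.6}$$

### A.5 Lower bound

Write $d=d_p(\mu_n,\nu_m)$ and $\omega=\omega_{r_*}$. Adding the same independent vector with density $\omega$ to both points of an optimal coupling gives a coupling $\pi$ of $\omega*\mu_n$ and $\omega*\nu_m$ with cost $d^p$.

Let $U$ be a ball containing the $1$-neighbourhood of $D$. We have $\nabla\cdot J_n=\omega*\xi-\omega_1*\xi$. The function $\omega_1*\xi$ has integral zero and is $O(L^{-1/2})$. Integration by parts and Poincaré's inequality give, for every Lipschitz $f$,
$$\frac1{\varepsilon_n}\int\big(f(y)-f(x)\big)\,d\pi\ \ge\ \int\nabla f\cdot J_n-C\|\nabla f\|_{L^2(U)}\|\omega_1*\xi\|_{L^2}. \tag{A.7}$$
Take $G\in\mathcal G$, $h\in C_c^\infty(D)$ and $f_n$ from Lemma A.4. By (A.3),
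$$\int\nabla f_n\cdot J_n\longrightarrow\mathrm E[G\cdot J]\int_Dh\sqrt\rho\,dx. \tag{A.8}$$

**The case $p>1$.** Fix $0<b<\min(1,p-1)$, and let $[\,\cdot\,]_b$ be the Hölder seminorm. Taylor's formula and Hölder's inequality give
$$\int\big(f_n(y)-f_n(x)\big)\,d\pi\le d\,\Big(\int\|\nabla f_n\|_*^{p'}\,\omega*\mu_n\,dx\Big)^{1/p'}+C[\nabla f_n]_b\,d^{1+b}.$$
By (A.3), the integral in parentheses converges to $\mathrm E\|G\|_*^{p'}\int|h|^{p'}\rho$.

For the last term use the Gagliardo–Nirenberg inequality
$$[v]_b\le C\|v\|_{L^q}^{1-\vartheta}\|\nabla v\|_{L^q}^{\vartheta},\qquad \vartheta=b+2/q<1.$$
It shows that $[\nabla f_n]_b$ is of order at most $n^{\tau\vartheta/2}$ in probability. Choose $q$ so large that $\tau\vartheta<b$. By (A.5), $[\nabla f_n]_b\,d^{1+b}/\varepsilon_n$ then tends to zero in probability.

So, up to an error that vanishes in probability, (A.7) and (A.8) give
$$\frac d{\varepsilon_n}\ \ge\ \frac{\mathrm E[G\cdot J]\int h\sqrt\rho}{\big(\mathrm E\|G\|_*^{p'}\int|h|^{p'}\rho\big)^{1/p'}}.$$
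Let $G\to G_*$ as in Lemma A.2, and let $h\to\rho^{(1-p)/2}$ in $L^{p'}(D)$. The limit of the right-hand side is at least $\ell$.

**The case $p=1$.** The test function must now be Lipschitz with constant close to $1$. We use a scalar form of the sharp truncation theorem of Müller (1999), and include its proof.

**Lemma A.5.** *Let $0<\vartheta<1$ and $f\in C_c^1(\mathbb R^2)$, and put $\psi=(\|\nabla f\|_*-1)_+$. There is a function $g$, Lipschitz with constant $1+\vartheta$ for $\|\cdot\|$, such that $\|\nabla f-\nabla g\|_{L^2}\le C_\vartheta\|\psi\|_{L^2}$.*

*Proof.* Given $x\ne y$, integrate $\nabla f$ along the broken line from $x$ to $z$ to $y$. Average over $z$ in the $\|\cdot\|$-ball of radius $\vartheta\|x-y\|/4$ about the midpoint. Each broken line has length at most $(1+\vartheta/2)\|x-y\|$. With $\mathcal M$ the Hardy–Littlewood maximal operator, this gives
$$|f(x)-f(y)|\le\|x-y\|\Big(1+\frac\vartheta2+C\vartheta^{-2}\big(\mathcal M\psi(x)+\mathcal M\psi(y)\big)\Big).$$
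Hence $f$ has Lipschitz constant $1+\vartheta$ on $E=\{\mathcal M\psi\le c\vartheta^3\}$. Let $g$ be a McShane extension of $f|_E$.

The two gradients agree almost everywhere on $E$. Off $E$ they differ by at most $C(1+\psi)$. The maximal theorem gives $|E^c|\le C_\vartheta\|\psi\|_{L^2}^2$, and the bound follows. ∎

Take $0\le h\le1$ and $G\in\mathcal G$ with $\mathrm E|G-G_*|^2\le\zeta^2$. Put $\psi_n=(\|\nabla f_n\|_*-1)_+$. Since $\|G_*\|_*\le1$ almost surely, (A.3) gives $\limsup\mathrm E\|\psi_n\|_{L^2}^2\le C\zeta^2$.

Apply (A.7) to the truncation of $f_n$ from Lemma A.5. This gives, for each realization,
$$(1+\vartheta)\frac d{\varepsilon_n}\ \ge\ \int\nabla f_n\cdot J_n-C_\vartheta\|\psi_n\|_{L^2}\|J_n\|_{L^2}-C\|\omega_1*\xi\|_{L^2}.$$
The expectation of the middle term is at most $C_\vartheta\zeta+o(1)$, and that of the last term tends to zero. Use (A.8), and then let $\zeta\to0$, $h\uparrow1$ and $\vartheta\to0$, in that order. The resulting lower bound is $\alpha_1\int\sqrt\rho=\ell$.

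In both cases $\mathrm P(d/\varepsilon_n<\ell-\epsilon)\to0$ for every $\epsilon>0$. Together with (A.5) and (A.6), this shows that $d/\varepsilon_n\to\ell$ in every $L^q(\mathrm P)$ with $q$ finite. Since $\varepsilon_n^2=\log n/(2N)$, Theorem 4.1 follows from Proposition B.2 below.

## B Value of the constant

### B.1 Covariances with constant coefficients

For a profile $P$ put $\mathrm C(P)=4\pi\int PP^{\mathrm T}d\theta$. Then $\sqrt{4\pi}\,\mathcal W(s,t;P)$ has covariance $(t-s)\mathrm C(P)$.

**Proposition B.1.** *Every $P\in P_I+\mathfrak S$ has $\det\mathrm C(P)\ge1$. If $H$ is symmetric positive definite with $\det H=1$, then $P_H\in P_I+\mathfrak S$ and $\mathrm C(P_H)=H$. Every matrix in $\Sigma$ equals $\mathrm C(P)$ for some $P\in P_I+\mathfrak S$, which can be chosen to depend continuously on the matrix.*

*Proof.* The integral $\int(e^{\mathrm T}H^{-1}e)^{-1}d\theta$ is twice the area of the ellipse $z^{\mathrm T}H^{-1}z\le1$, so it equals $2\pi$. Hence $P_H-P_I\in\mathfrak S$.

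The profile $H^{-1}P_H$ belongs to the gradient of $(4\pi)^{-1}\log(z^{\mathrm T}H^{-1}z)$, so it lies in $\mathfrak G$. For $P\in P_I+\mathfrak S$ it is therefore orthogonal to $P-P_H$, and
$$\operatorname{tr}\big(H^{-1}\mathrm C(P)\big)=2+4\pi\int(P-P_H)^{\mathrm T}H^{-1}(P-P_H)\,d\theta\ \ge\ 2.$$
The infimum of the left-hand side over $H$ is $2\sqrt{\det\mathrm C(P)}$, which proves the first claim. For $P=P_H$, the matrix $H^{-1/2}\mathrm C(P)H^{-1/2}$ has trace $2$ and determinant at least $1$, so it is the identity.

Finally, let $\mathsf R$ be the rotation by $90^\circ$ and let $s\ge0$. The profile $P=P_H+s\mathsf RH^{-1}P_H$ lies in $P_I+\mathfrak S$, and
$$\mathrm C(P)=H+s(\mathsf R+\mathsf R^{\mathrm T})+s^2\mathsf RH^{-1}\mathsf R^{\mathrm T}=(1+s^2)H.\qquad∎$$

### B.2 Varying coefficients

**Proposition B.2.** $\alpha_p^p=(4\pi)^{-p/2}\Lambda_p$.

*Proof.* Let $S\in\mathcal S$. On a suitable grid $0=t_0<\dots<t_k=1$,
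$$J+S=\sum_i\mathcal W(t_{i-1},t_i;P_i),$$
where $P_i\in P_I+\mathfrak S$ is bounded and $\mathcal F_{t_{i-1}}$-measurable. By Proposition B.1, $\sigma_i=\mathrm C(P_i)^{1/2}$ lies in $\Sigma$. The process defined by
$$B_t-B_{t_{i-1}}=\sqrt{4\pi}\,\sigma_i^{-1}\mathcal W(t_{i-1},t;P_i),\qquad t_{i-1}\le t\le t_i, \tag{B.1}$$
is an $(\mathcal F_t)$-Brownian motion, and
$$\sqrt{4\pi}\,(J+S)=\sum_i\sigma_i(B_{t_i}-B_{t_{i-1}}).$$

Condition on the path of $B$. Its increments after $t_{i-1}$ are independent of $\mathcal F_{t_{i-1}}$. So $\sigma_i$ is replaced by $\mathrm E[\sigma_i\mid B_s,\ s\le t_{i-1}]$, which lies in $\Sigma$ by convexity. Jensen's inequality gives $(4\pi)^{p/2}\mathrm E\|J+S\|^p\ge\Lambda_p$.

Conversely, step processes suffice in Equation (5). To see this, replace $\sigma$ on each interval of a fine uniform grid by its average over the preceding interval, and by $I$ on the first interval. The result is bounded and $\Sigma$-valued, and the stochastic integrals converge in every $L^q$.

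So let each $\sigma_i$ be a bounded function of the Brownian path up to time $t_{i-1}$. Construct $B$ from $\mathcal W$ recursively by (B.1), taking for $P_i$ the profile from Proposition B.1 with $\mathrm C(P_i)=\sigma_i^2$. Then
$$(4\pi)^{-1/2}\int_0^1\sigma\,dB=J+Z,\qquad Z=\sum_i\mathcal W(t_{i-1},t_i;P_i-P_I).$$
The vector $Z$ is centred, has all moments, and is orthogonal to $\mathcal G$. By Lemma A.1 it lies in the closure of $\mathcal S$ in $L^{\max(p,2)}$. Hence $\alpha_p^p\le\mathrm E\|J+Z\|^p$, and we take the infimum over $\sigma$. ∎

### B.3 Proof of Theorem 4.2

Put $v=\sqrt2\,w$, so that $\det D^2v=4/v^2$. By uniqueness $v$ is even, so its minimum is $v(0)<0$. Define
$$V(z)=\max_{y\in K}\big(z\cdot y-v(y)\big).$$
Then $V(0)=|v(0)|$ and $\|z\|\le V(z)\le\|z\|+|v(0)|$.

**The maximum is attained in the interior.** Suppose that it is attained at $y_0\in\partial K$. Then $z\neq0$ and $0\ge v(y)\ge-|z||y-y_0|$ on $K$. The functions $v_r(y)=v(y_0+ry)/r$ satisfy
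$$\det D^2v_r=\frac4{v_r^2}\ge\frac4{|z|^2|y|^2}.$$
By convexity they decrease, as $r\downarrow0$, to a finite convex function $v_0$ that is homogeneous of degree one. The convergence is locally uniform in the interior of the tangent cone of $K$ at $y_0$.

All subgradients of $v_0$ in that interior lie on the boundary of the convex set $\{\zeta:\zeta\cdot y\le v_0(y)\text{ for all }y\text{ in the open cone}\}$. So the Monge–Ampère measure of $v_0$ is zero. But Monge–Ampère measures converge weakly under locally uniform convergence of convex functions (Gutiérrez, 2016, Section 1.2). This contradicts the lower bound on $\det D^2v_r$.

**The Bellman equation.** It follows that $V$ is smooth. At $y=\nabla V(z)$ we have $D^2V(z)=(D^2v(y))^{-1}$ and
$$V(z)-z\cdot\nabla V(z)=|v(y)|=2\sqrt{\det D^2V(z)}.$$
For $t>0$, the function $u(t,z)=\sqrt t\,V(z/\sqrt t)$ therefore satisfies
$$\partial_tu=\sqrt{\det D^2u}=\min_{\sigma\in\Sigma}\tfrac12\operatorname{tr}(\sigma^2D^2u),\qquad \|z\|\le u(t,z)\le\|z\|+\sqrt t\,|v(0)|.$$
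The minimum is attained at $\sigma^2=H$, where
$$H=\sqrt{\det D^2u}\;(D^2u)^{-1}. \tag{B.2}$$

**Verification.** Let $M_t=\int_0^t\sigma\,dB$ for an admissible $\sigma$. Since $\nabla u\in K$ is bounded, Itô's formula shows that $u(1-t,M_t)$ is a submartingale for $t<1$. Letting $t\uparrow1$ gives $\mathrm E\|M_1\|\ge u(1,0)$.

For the reverse inequality, fix $R>0$ and $0<\epsilon<1$. Solve $dM_t=H(1-t,M_t)^{1/2}dB_t$ from $M_0=0$, with $H$ from (B.2). Stop at the first time $\tau$ at which $\|M_t\|=R$ or $t=1-\epsilon$, and continue with $\sigma=I$. The coefficients are smooth up to $\tau$, so there is a strong solution and the control is bounded.

Up to $\tau$ the process $u(1-t,M_t)$ is a martingale. Hence $\mathrm E\|M_\tau\|\le u(1,0)$ and $\mathrm P(\tau<1-\epsilon)\le u(1,0)/R$. It follows that
$$\mathrm E\|M_1\|\le u(1,0)+C\,\mathrm E\sqrt{1-\tau}\le u(1,0)+C\Big(\sqrt\epsilon+\frac{u(1,0)}R\Big).$$
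Letting $\epsilon\to0$ and $R\to\infty$ gives $\Lambda_1=u(1,0)=\sqrt2\,|w(0)|$. ∎

## References

Ajtai, M., Komlós, J. and Tusnády, G. (1984). On optimal matchings. *Combinatorica* 4, 259–264.

Ambrosio, L., Gigli, N. and Savaré, G. (2008). *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser.

Ambrosio, L., Goldman, M. and Trevisan, D. (2022). On the quadratic random matching problem in two-dimensional domains. *Electron. J. Probab.* 27.

Ambrosio, L., Stra, F. and Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields* 173, 433–477.

Ambrosio, L., Vitillaro, F. and Trevisan, D. (2024). Sharp PDE estimates for random two-dimensional bipartite matching with power cost function. arXiv preprint.

Barthe, F. and Bordenave, C. (2013). Combinatorial optimization over two random point sets. In *Séminaire de Probabilités XLV*. Springer.

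Benedetto, D. and Caglioti, E. (2020). Euclidean random matching in 2D for non-constant densities. *J. Stat. Phys.* 181.

Bobkov, S. G. and Ledoux, M. (2021). A simple Fourier analytic proof of the AKT optimal matching theorem. *Ann. Appl. Probab.* 31.

Bogovskii, M. E. (1979). Solution of the first boundary value problem for the equation of continuity of an incompressible medium. *Soviet Math. Dokl.* 20.

Caracciolo, S., Lucibello, C., Parisi, G. and Sicuro, G. (2014). Scaling hypothesis for the Euclidean bipartite matching problem. *Phys. Rev. E* 90, 012118.

Chatzigeorgiou, G., Morfe, P., Otto, F. and Wang, L. (2022). The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv preprint.

Cheng, S. Y. and Yau, S. T. (1977). On the regularity of the Monge–Ampère equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$. *Comm. Pure Appl. Math.* 30, 41–68.

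Dobrić, V. and Yukich, J. E. (1995). Asymptotics for transportation cost in high dimensions. *J. Theoret. Probab.* 8, 97–118.

Fuglstad, G.-A., Lindgren, F., Simpson, D. and Rue, H. (2015). Exploring a new class of non-stationary spatial Gaussian random fields with varying local anisotropy. *Statist. Sinica* 25, 115–133. arXiv:1304.6949.

Galdi, G. P. (2011). *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed. Springer.

Gaveau, B. (1977). Méthodes de contrôle optimal en analyse complexe I. *J. Funct. Anal.* 25, 391–411.

Goldman, M. and Trevisan, D. (2021). Convergence of asymptotic costs for random Euclidean matching problems. *Probab. Math. Phys.* 2.

Gutiérrez, C. E. (2016). *The Monge–Ampère Equation*, 2nd ed. Birkhäuser.

Jikov, V. V., Kozlov, S. M. and Oleinik, O. A. (1994). *Homogenization of Differential Operators and Integral Functionals*. Springer.

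Le, N. Q. (2022). Optimal boundary regularity for some singular Monge–Ampère equations on bounded convex domains. *Discrete Contin. Dyn. Syst.* 42.

Lindgren, F., Rue, H. and Lindström, J. (2011). An explicit link between Gaussian fields and Gaussian Markov random fields: the stochastic partial differential equation approach. *J. R. Stat. Soc. B* 73, 423–498.

Müller, S. (1999). A sharp version of Zhang's theorem on truncating sequences of gradients. *Trans. Amer. Math. Soc.* 351, 4585–4597.

Talagrand, M. (2014). *Upper and Lower Bounds for Stochastic Processes*. Springer.
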